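\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\eff}{{\rm eff}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\done}{\hfill{$\Box$}}

\begin{document}

\title{\large\bf The Best Achievable D-efficiency of\\ Constrained Exact Allocations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the selection of $n$ participants from strata of limited size for a model with $p\le n$ parameters. We develop a lift-one rounding algorithm that finds, in deterministic polynomial time and for information matrices of any rank, a feasible exact allocation with D-efficiency at least $\gamma(p/n)$, where $\gamma(t)=e^{-1}(1-t)^{-(1-t)/t}$. We prove that this is optimal at every ratio $p/n$: any larger constant is NP-hard to guarantee, even for linear models. The case $n=p$ determines the optimal base $\sqrt e$ for approximating the maximum subdeterminant and the largest simplex. For rank-one information under a general matroid constraint, we raise the known efficiency guarantee from $e^{-2}$ to $1/(2e)$.
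\end{abstract}

{\it Key words and phrases:}
D-efficiency, Exact design, Hardness of approximation, Lift-one algorithm, Stratified sampling

\section{Introduction}\label{sec:intro}

Suppose a paid study can afford $n$ participants and more than $n$ people have volunteered. The volunteers fall into $m$ strata, with $N_i$ of them in the $i$th. Each participant from that stratum contributes a $p\times p$ Fisher information matrix $\bF_i$. The investigators must choose integers $n_i\le N_i$ with sum $n$ so that $\det(\sum_i n_i\bF_i)$ is large. We ask how well this can be done in polynomial time. Performance is measured by D-efficiency, the $p$th root of the ratio between the achieved and the optimal determinant.

Huang, Tong and Yang (2022) replaced the proportions $n_i/n$ by real weights in a closed convex set $S$ and proposed the constrained lift-one algorithm. Their main result, Theorem~3, states that the weights reported by the algorithm are D-optimal in $S$, provided that every $\bF_i$ is singular. It gives no bound on the running time. It also gives no guarantee for the integer allocation that is actually used for sampling, and their round-off step can return a singular design (Example~\ref{ex:fail}). The first issue can be handled by known arguments for Frank--Wolfe methods (Khachiyan, 1996; Zhao and Freund, 2023). The second is our subject.

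Guarantees for integer allocations have been studied mainly for rank-one matrices $\bF_i=\bh_i\bh_i^T$. Without the bounds $N_i$, the efficiency
\begin{equation}\label{eq:c}
c(n,p)=\left\{\frac{n!}{(n-p)!\,n^p}\right\}^{1/p}
\end{equation}
is attained by derandomizing sampling with replacement; see Nikolov (2015) for $n=p$, and Singh and Xie (2020) and Lau, Wang and Zhou (2024) for $n\ge p$. With the bounds, which is known as design without repetitions, the guarantees are weaker. Singh and Xie (2020) obtained $1/e$ for all $n\ge p$, and $1-\epsilon$ once $n$ is of order $p/\epsilon+\epsilon^{-2}\log(1/\epsilon)$. Lau and Zhou (2022), following Madan et al.\ (2019), obtained $1-(p+1)/n$ by an exchange algorithm. Lau, Wang and Zhou (2024) left the extension of their method to this setting open. For matroid constraints, constant efficiency was reached only recently (Sun and Vondr\'ak, 2026; Bansal and Xu, 2026; Bansal et al., 2026), and the best general constant is $e^{-2}$ (Laddha, 2026).

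Less is known about what cannot be achieved. For $n=p$, it is NP-hard to guarantee some constant efficiency below $1$ (Di Summa et al., 2015; see also Koutis, 2006, and \c{C}ivril and Magdon-Ismail, 2013). To our knowledge, the optimal constant was not known for any ratio $p/n$, with or without the bounds $N_i$.

In this paper, we determine that constant for every ratio (Section~\ref{sec:setup}). We first show that lift-one moves can round any approximate allocation with efficiency factor $c(n,p)$, while respecting the bounds $N_i$ and for any ranks of the $\bF_i$ (Section~\ref{sec:alg}). We then prove a matching NP-hardness result (Section~\ref{sec:hard}), which also shows that the base of the exponent in Nikolov's algorithm is optimal. Section~\ref{sec:group} treats constraints on groups of settings. The proofs are collected in the Supplementary Material.

\section{Constrained Exact Allocation}\label{sec:setup}

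Let $\bF_1,\ldots,\bF_m$ be positive semi-definite $p\times p$ matrices, $p\ge2$. They may come from a generalized linear model, a multinomial logistic model or any other regular model. They may be evaluated at assumed parameter values (local D-optimality) or averaged over a prior (EW D-optimality). Write $\bF(\bw)=\sum_iw_i\bF_i$ and $f(\bw)=\det\bF(\bw)$.

An {\it approximate} allocation is a point of $S_0=\{\bw\in\mathbb R^m\mid w_i\ge0,\ \sum_iw_i=1\}$. An {\it exact} allocation is a vector $\bn$ of nonnegative integers with sum $n$. Given a closed convex $S\subseteq S_0$, we assume $f_*=\max_Sf>0$ and put $\eff(\bw)=\{f(\bw)/f_*\}^{1/p}$. For strata of sizes $N_1,\ldots,N_m$ with $\sum_iN_i\ge n$, the feasible set is
\begin{equation}\label{eq:S}
S=\{\bw\in S_0\mid nw_i\le N_i,\ i=1,\ldots,m\}.
\end{equation}

For $0<t\le1$, define
\[
\gamma(t)=\exp\left\{\frac1t\int_0^t\log(1-x)\,dx\right\}=e^{-1}(1-t)^{-(1-t)/t},
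\]
so that $\gamma(1)=1/e$. The number $\log c(n,p)$ is the left Riemann sum of this average with $t=p/n$ and mesh $1/n$. Since $\log(1-x)$ has slope at most $-1$, and $\log(1-t)\le-t$, we have
\begin{equation}\label{eq:cgamma}
c(n,p)\ge\Big(1+\frac1{2n}\Big)\gamma(p/n),\qquad \gamma(t)\ge e^{-t}.
\end{equation}

\begin{theorem}\label{thm:main}
(i) Let the $\bF_i$ be rational, let $n\ge p$, and let $S$ be given by \eqref{eq:S}. A deterministic algorithm, running in time polynomial in $n$ and the input length, returns an exact allocation with $n_i\le N_i$ for all $i$ and
\[
\eff(\bn/n)\ge\gamma(p/n).
\]
(ii) Fix a rational $t\in(0,1]$ and $0<\epsilon<1-\gamma(t)$. Given $\bF_i=\bh_i\bh_i^T$ with $\bh_i\in\mathbb Q^p$, an integer $n=p/t\le m$, and a rational $\phi>0$, it is NP-hard to distinguish between the following cases:
\begin{itemize}
\item[(a)] some exact allocation with all $n_i\le1$ has $f(\bn)\ge\phi$;
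\item[(b)] every exact allocation has $f(\bn)\le\{\gamma(t)+\epsilon\}^p\phi$.
\end{itemize}
\end{theorem}

Thus, unless ${\rm P}={\rm NP}$, the best efficiency that a deterministic polynomial-time algorithm can guarantee at ratio $t$ is exactly $\gamma(t)$. Part (i) compares the output with the best approximate allocation. Part (ii) rules out a better constant even relative to the best exact allocation. It applies to any choice of bounds $N_i\ge1$, including $N_i=n$, which imposes no constraint.

\begin{example}\label{ex:paid}
In the main-effects logistic model of Huang et al.\ (2022, Example~6), $n=200$ volunteers are selected from six strata and $p=4$. Theorem~\ref{thm:main} guarantees efficiency above $98.9\%$ for all parameter values and stratum sizes. For $n=p$, $2p$, $5p$ and $10p$, the optimal guarantees are about $0.368$, $0.736$, $0.898$ and $0.950$. Since $\gamma(t)=1-t/2+O(t^2)$, the loss for large samples is half of that in the bound $1-(p+1)/n$, and the factor $1/2$ cannot be reduced.
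\done
\end{example}

\begin{remark}
The condition $n\ge p$ cannot be dropped. For $n<p$ and diagonal $0/1$ matrices $\bF_i$, deciding whether a nonsingular exact allocation exists is the Set Cover problem.
\done
\end{remark}

\section{Lift-one Rounding Algorithm}\label{sec:alg}

\subsection{An example in which rounding down fails}

The round-off algorithm of Huang et al.\ (2022) starts from $n_i=\lfloor nw_i\rfloor$ and adds the remaining units greedily, breaking ties arbitrarily.

\begin{example}\label{ex:fail}
Let $n=p=3$, let the $\bh_i$ be the four vectors $(1,\pm1,\pm1)^T$, and let $N_i=2$. The D-optimal weights are all $1/4$, so the greedy rule starts from $\bn={\mathbf 0}$. In its first two steps every candidate has determinant zero. It may therefore choose one setting twice and end with efficiency $0$. Algorithm~\ref{alg:round} below chooses three different settings, with efficiency $(16/27)^{1/3}\approx0.84$.
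\done
\end{example}

\subsection{Approximate allocations in a bounded number of rounds}

We first give the constrained lift-one algorithm a stopping rule. The linear program in Step~$3^\circ$ is equivalent to that of Huang et al.\ (2022), but it is solved in every round.

\begin{algorithm}\label{alg:approx}
{\bf Constrained lift-one algorithm with tolerance $\epsilon\in(0,1]$}
\begin{itemize}
\item[$1^\circ$] Take $\bw\in S$ with $f(\bw)>0$.
\item[$2^\circ$] (Optional.) For each $i$ with $w_i<1$ in turn, change $w_i$ and rescale the other weights proportionally so as to maximize $f$ within $S$.
\item[$3^\circ$] Find $\bw_o\in S$ maximizing $p^{-1}\tr\{\bF(\bw)^{-1}\bF(\bw_o)\}$, and call the maximum $\rho$. If $\rho\le1+\epsilon$, return $\bw$.
\item[$4^\circ$] Replace $\bw$ by $(1-\alpha)\bw+\alpha\bw_o$, where $\alpha=(\rho-1)/(p\rho-1)$ or $\alpha$ is found by exact line search. Go to Step~$2^\circ$.
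\end{itemize}
\end{algorithm}

\begin{theorem}\label{thm:approx}
Let $S\subseteq S_0$ be closed and convex, and let the starting allocation have efficiency $e^{-g_0}$. Algorithm~\ref{alg:approx} stops within $3p\log\max\{g_0,1\}+10p/\epsilon+3$ rounds and returns $\bw\in S$ with $\eff(\bw)\ge1/(1+\epsilon)$.
\end{theorem}

The proof follows Khachiyan (1996), and bounds of this type are known (Zhao and Freund, 2023). We include it to make Theorem~\ref{thm:main}(i) self-contained.

\subsection{New algorithm for exact allocations}

Write $(k)_j=k(k-1)\cdots(k-j+1)$, with $(k)_0=1$. For positive semi-definite $A$ and $Y$, define
\begin{equation}\label{eq:Q}
Q_k(A,Y)=\sum_{j=0}^p(k)_j\,[x^j]\det(A+xY),
\end{equation}
where $[x^j]$ extracts a coefficient. In particular, $Q_0(A,Y)=\det A$ does not involve $Y$. In the rank-one case, $Q_k(A,Y)$ is the expected determinant after adding to $A$ the information from $k$ independent draws with mean information $Y$. This is the quantity used by Singh and Xie (2020) and Lau, Wang and Zhou (2024) for sampling with replacement. We show that it can also guide a selection without replacement.

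\begin{algorithm}\label{alg:round}
{\bf Lift-one rounding of $\bw\in S_0$, with prior information $\bF_0$}
\begin{itemize}
\item[$1^\circ$] Split each setting $i$ with $w_i>0$ into $\lceil nw_i\rceil$ slots. Each of these slots $a$ has matrix $\bF_a=\bF_i$ and weight $\omega_a=w_i/\lceil nw_i\rceil$. Set $A=\bF_0$ and $k=n$.
\item[$2^\circ$] Select a remaining slot $a$ maximizing $Q_{k-1}(A+\bF_a,Y_a)$, where $Y_a=\sum_{b\ne a}\omega_b\bF_b/(1-\omega_a)$.
\item[$3^\circ$] Add $\bF_a$ to $A$, delete slot $a$, and decrease $k$ by one. If $k>0$, divide the remaining weights by $1-\omega_a$ and go to Step~$2^\circ$.
\item[$4^\circ$] Return the numbers $n_i$ of selected slots from the $m$ settings.
\end{itemize}
\end{algorithm}

Each round is a lift-one move. The share $k\omega_a\le1$ of one slot is lifted to a whole participant, and the other shares shrink proportionally. The key fact is that some such move does not decrease $Q$.

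\begin{lemma}\label{lem:lift}
Let $k\ge1$, let $A$ and the $\bF_a$ be positive semi-definite, and let $0<\omega_a\le1/k$ with $\sum_a\omega_a=1$. Put $Y=\sum_a\omega_a\bF_a$. Then
\[
\max_aQ_{k-1}(A+\bF_a,Y_a)\ge Q_k(A,Y).
\]
\end{lemma}

\begin{theorem}\label{thm:round}
For every $\bw\in S_0$, every $n\ge p$ and every positive semi-definite $\bF_0$, Algorithm~\ref{alg:round} returns an exact allocation with $n_i\le\lceil nw_i\rceil$ for all $i$ and
\[
\det\{\bF_0+\bF(\bn)\}\ge c(n,p)^p\det\{\bF_0+n\bF(\bw)\}.
\]
\end{theorem}

With $\bF_0=0$, the two algorithms together give $\eff(\bn/n)\ge c(n,p)/(1+\epsilon)$ for every closed convex $S$. A general $S$ need not contain $\bn/n$, or any exact allocation at all. For the set \eqref{eq:S}, feasibility follows from $\lceil nw_i\rceil\le N_i$.

\section{Optimality of the Efficiency Bound}\label{sec:hard}

\subsection{From Label Cover to an allocation problem}\label{sec:reduction}

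A {\it Label Cover} instance consists of a bipartite graph on $V\cup U$ and a map $\pi_{vu}:[L]\to[L]$ for each edge $v\sim u$, where $[L]=\{1,\ldots,L\}$. A labeling assigns a label $\sigma(v)$ to each $v\in V$ and a label $\tau(u)$ to each $u\in U$. It satisfies an edge if $\pi_{vu}(\sigma(v))=\tau(u)$. The {\it value} of the instance is the largest fraction of edges satisfied by a labeling.

We use the following standard theorem (Arora et al., 1998; Raz, 1998; see Feige, 1998, for regularity). {\it For each $\delta>0$ there are integers $\kappa,D,L$ such that it is NP-hard to distinguish value $1$ from value at most $\delta$, among instances in which every $v\in V$ has degree $\kappa$ and every $u\in U$ has degree $D$.}

Our construction is a geometric analogue of the partition systems used by Feige (1998) for Set Cover. Each $u$ receives a block of coordinates, and each label of $u$ specifies an orthogonal transformation of that block. Settings that agree on the labels fit together into an orthogonal design. Settings that disagree behave like independent random vectors, and $\gamma(t)$ is the limiting efficiency of a random design. Label Cover was used for volume maximization, with a different construction, by \c{C}ivril and Magdon-Ismail (2013).

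Let $t=t_1/t_2$ with positive integers $t_1\le t_2$. For a large integer $j_0$, put
\[
r=2^{j_0}t_1,\qquad s=\kappa r/t,\qquad q=Dr,\qquad p=q|U|=\kappa r|V|,\qquad n=s|V|.
\]
Then $p/n=t$. For every positive integer $b$, a Hadamard matrix of order $2^jb$ exists for all large $j$ (Wallis, 1976). Take one of order $s$, divide it by $\sqrt s$, and cut its first $\kappa r$ rows into $r\times s$ blocks $H_1,\ldots,H_\kappa$.

Suppose that $u$ is the $j$th neighbor of $v$, and $v$ is the $i$th neighbor of $u$. Let $B_{vu}$ be the $q\times s$ matrix with $H_j$ in its $i$th group of $r$ rows and zeros elsewhere. We say that these $r$ rows {\it belong to} $v$. Each column of $B_{vu}$ has squared length $t/\kappa$, and
\begin{equation}\label{eq:B}
\sum_{v\sim u}B_{vu}B_{vu}^T=I_q,\qquad B_{vu}B_{vu'}^T=0\quad(u\ne u').
\end{equation}

Let $O=(O_{u\tau})_{u\in U,\tau\in[L]}$ be a family of $q\times q$ orthogonal matrices. For $v\in V$ and $\sigma\in[L]$, let $X_{v\sigma}$ be the $p\times s$ matrix whose $u$th block of $q$ rows is $O_{u,\pi_{vu}(\sigma)}B_{vu}$ if $u\sim v$, and zero otherwise. The experimental settings are the $m=Ls|V|$ columns of these matrices. Each has squared length $t$.

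We record an allocation by diagonal $s\times s$ matrices $\Delta_{v\sigma}$ that count how often each column is used. Its information matrix is
\begin{equation}\label{eq:M}
M(O)=\sum_{v,\sigma}X_{v\sigma}\Delta_{v\sigma}X_{v\sigma}^T.
\end{equation}

\begin{lemma}\label{lem:yes}
If the instance has value $1$, then some allocation of $n$ units to distinct settings has $M(O)=I_p$ for every $O$.
\end{lemma}

\subsection{Upper bounds on the determinant}

Below, $E$ denotes expectation when the $O_{u\tau}$ are independent and uniformly distributed on the orthogonal group. We first bound the determinant of a single allocation.

\begin{lemma}\label{lem:moment}
For each $\epsilon\in(0,1)$ there are $\delta,\eta>0$, depending only on $t$ and $\epsilon$, with the following property. If the instance has value at most $\delta$ and $e\sqrt q+2^L\le e^{\epsilon q}$, then every fixed allocation of at most $n$ units satisfies
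\[
E\det\{M(O)+\eta I\}\le\{\gamma(t)e^{6\epsilon}\}^p.
\]
\end{lemma}

An allocation may of course be chosen after $O$ is known. The next lemma provides a single deterministic $O$ that works for all allocations with bounded counts.

\begin{lemma}\label{lem:derand}
Fix $t,\kappa,D,L$, numbers $\epsilon,\eta>0$ and an integer $K\ge1$. For every sufficiently large fixed $j_0$, there is a polynomial-time algorithm that assigns to each instance a family $O^*$ of rational orthogonal matrices such that
\[
\log\det\{M(O^*)+\eta I\}\le E\log\det\{M(O)+\eta I\}+3\epsilon p
\]
for all allocations that use each setting at most $K$ times.
\end{lemma}

Settings used more than $K$ times span few dimensions and have little effect. Lemmas~\ref{lem:yes}--\ref{lem:derand} then yield Theorem~\ref{thm:main}(ii). Its case $t=1$ has the following consequence.

\begin{corollary}\label{cor:simplex}
For every constant $1<b<\sqrt e$, it is NP-hard to approximate within a factor $b^p$ either the largest absolute $p\times p$ subdeterminant of a rational $p\times m$ matrix, or the largest volume of a simplex in the convex hull of $m$ points of $\mathbb Q^p$.
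\end{corollary}

Nikolov (2015) approximates both quantities within $e^{p/2+o(p)}$, so the base $\sqrt e$ is exact.

\section{Exact Allocations under Group Constraints}\label{sec:group}

When volunteers are also assigned to treatments, one bound applies to a whole group of settings. If the groups are few and large, Theorem~\ref{thm:round} can be applied to one group at a time.

\begin{example}\label{ex:trauma}
The trauma study in Huang et al.\ (2022, Examples~2 and~8) uses a cumulative logit model with $p=12$. It selects $n=600$ patients from two severity groups of sizes $392$ and $410$, with four doses available in each. The total $k$ of the first group lies between $190$ and $392$.

For each such integer $k$, run Algorithm~\ref{alg:approx} with group totals $k$ and $600-k$. Then round the groups in turn by Algorithm~\ref{alg:round}, using the current information of the other group as $\bF_0$. Relative to the optimal exact allocation, the best result has efficiency at least
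\[
\min_k\frac{c(k,12)\,c(600-k,12)}{1+\epsilon}>\frac{0.957}{1+\epsilon}.
\]
\done
\end{example}

For arbitrarily many groups, we restrict attention to rank-one information and use the language of matroids. Each element $a$ of a finite set $\Omega$ has a vector $\bh_a\in\mathbb Q^p$. The feasible selections are the bases $B$ of a matroid of rank $n\ge p$, given by an independence oracle. Write $f(J)=\det(\sum_{a\in J}\bh_a\bh_a^T)$ for $J\subseteq\Omega$, and assume ${\rm OPT}=\max_Bf(B)>0$.

A polynomial with nonnegative coefficients is {\it completely log-concave} if it and all its iterated derivatives in nonnegative directions are log-concave or zero on the positive orthant. It is {\it real stable} if it does not vanish when all variables have positive imaginary part; we include the zero polynomial. Both classes are closed under such derivatives and under setting variables to zero (Anari and Oveis Gharan, 2017; Anari, Oveis Gharan and Vinzant, 2018). For a multiaffine $g(y,z)$ and $\alpha\in[0,1]^\Omega$, put
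\[
\Phi(g)=\prod_a(\partial_{y_a}+\partial_{z_a})g\Big|_{y=z=0},\qquad
C_\alpha(g)=\inf_{y,z>0}\ g(y,z)\prod_a\frac{\alpha_a^{\alpha_a}}{y_a^{\alpha_a}z_a^{1-\alpha_a}}.
\]

We use the following result of Laddha (2026, Algorithm~1, Lemmas~3.2, 5.2--5.4 and 6.2--6.4, and Theorem~7.3), which relies on the counting algorithm of Chen and Liu (2026). Here $y^J=\prod_{a\in J}y_a$. {\it Given $\epsilon,\zeta\in(0,1)$, a randomized polynomial-time algorithm does the following with probability at least $1-\zeta$. It finds $\alpha\in[0,1]^\Omega$ with $\sum_a\alpha_a=p$ and a distribution $\nu(B)\propto\lambda^B$ on the bases, with $\lambda>0$, such that the completely log-concave polynomial
\begin{equation}\label{eq:g}
g(y,z)=\Big\{\sum_B\nu(B)\sum_{J\subseteq B,\,|J|=p}y^J\Big\}\Big\{\sum_{|J|=p}f(J)\,z^{\Omega\setminus J}\Big\}
\end{equation}
has $C_\alpha(g)\ge e^{-2\epsilon/3}\,{\rm OPT}$. It then returns a base with $f(B)\ge e^{-\epsilon/3}\Phi(g)$.}

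Laddha's constant $e^{-2}$ comes from the inequality $\Phi(g)\ge e^{-2p}C_\alpha(g)$ of Anari, Oveis Gharan and Vinzant (2018). A rescaling in their induction improves it. The stable case below is due to Anari and Oveis Gharan (2017).

\begin{lemma}\label{lem:clc}
Let $g$ be multiaffine and completely log-concave, and let $\sum_a\alpha_a=p$. Then $\Phi(g)\ge(2e)^{-p}C_\alpha(g)$. If $g$ is also real stable, then $\Phi(g)\ge e^{-p}C_\alpha(g)$.
\end{lemma}

\begin{theorem}\label{thm:matroid}
With probability at least $1-\zeta$, Laddha's algorithm returns a base with $f(B)\ge(2e)^{-p}e^{-\epsilon}\,{\rm OPT}$. If $\sum_By^B$ is real stable, the bound improves to $e^{-p-\epsilon}\,{\rm OPT}$. For this class of matroids, no randomized polynomial-time algorithm guarantees a constant efficiency above $1/e$ unless ${\rm NP}\subseteq{\rm BPP}$.
\end{theorem}

The stable class contains all partition matroids. It also contains the problem of choosing $n$ volunteers and assigning each to one of his or her admissible settings, since $\sum_By^B$ is then an elementary symmetric polynomial in sums of variables.

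\section{Conclusion}

For sampling under the constraints $n_i\le N_i$, the best D-efficiency that can be guaranteed in polynomial time is $\gamma(p/n)$, unless ${\rm P}={\rm NP}$. It is attained by following the constrained lift-one algorithm with lift-one rounding. In the worst case, neither the stratum sizes nor the ranks of the information matrices cost anything beyond the unconstrained linear model. The hardness result concerns problems in which $p$ grows, and it does not exclude better guarantees for a fixed small $p$.

One case remains unsettled. For rank-one information under an arbitrary matroid constraint, our results place the optimal constant between $1/(2e)$ and $1/e$. We have not been able to close this gap.

\section*{Supplementary Material}
\setcounter{section}{0}
\def\thesection{S\arabic{section}}

\section{Proofs}

\pf{Theorem~\ref{thm:approx}}
Consider $\bw$ at Step~$3^\circ$ and put $g=-\log\eff(\bw)$. For any $\bw'\in S$, the inequality of arithmetic and geometric means gives
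\[
\{f(\bw')/f(\bw)\}^{1/p}\le p^{-1}\tr\{\bF(\bw)^{-1}\bF(\bw')\}\le\rho.
\]
Hence $g\le\log\rho$, which proves the claim about the output.

The eigenvalues of $\bF(\bw)^{-1}\bF(\bw_o)$ are nonnegative and sum to $p\rho$. Therefore
\begin{equation}\label{eq:gain}
f\{(1-\alpha)\bw+\alpha\bw_o\}/f(\bw)\ge(1-\alpha)^{p-1}(1-\alpha+\alpha p\rho).
\end{equation}
For $\alpha=(\rho-1)/(p\rho-1)$, the right side equals
\[
\rho\left\{1+\frac{\rho-1}{(p-1)\rho}\right\}^{-(p-1)}\ge\rho\, e^{-1+1/\rho}.
\]
So Step~$4^\circ$ reduces $g$ by at least $\varphi(\log\rho)/p$, where $\varphi(x)=x-1+e^{-x}$. Step~$2^\circ$ does not increase $g$. For $x\ge0$, the function $\varphi$ is increasing and $\varphi(x)\ge\min\{x,x^2\}/3$.

While $g>1$, each round multiplies $g$ by at most $1-1/(3p)$. While $0<g\le1$, each round increases $1/g$ by at least $1/(3p)$. Thus $g\le\epsilon$ after at most $3p\log\max\{g_0,1\}+3p/\epsilon+2$ rounds. Every round that does not stop reduces $g$ by at least $\varphi\{\log(1+\epsilon)\}/p\ge\epsilon^2/(7p)$. Hence at most $7p/\epsilon+1$ further rounds occur.
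\done

\medskip
The proof of Lemma~\ref{lem:lift} uses two classical facts about the mixed discriminant $\mathcal D$, the symmetric multilinear form with $\mathcal D(X,\ldots,X)=\det X$. On positive semi-definite matrices it is nonnegative, and it satisfies Alexandrov's inequality
\[
\mathcal D(X,Z,\cdots)^2\ge\mathcal D(X,X,\cdots)\,\mathcal D(Z,Z,\cdots),
\]
where the omitted arguments are the same in all three terms (Schneider, 2014, Section~5.5).

For a positive definite $A$, let $T(X_1,\ldots,X_k)$ be the sum of the coefficients of all square-free monomials, including the constant term, in $\det(A+\sum_jx_jX_j)$. We write $X^{[j]}$ for an argument repeated $j$ times.

\begin{lemma}\label{lem:T}
The function $T$ is symmetric and affine in each argument, and $T(Y^{[k]})=Q_k(A,Y)$. On positive semi-definite arguments, it is positive and nondecreasing in each argument. For positive semi-definite $X$ and $Z$, the sequence $T(X^{[j]},Z^{[k-j]})$, $0\le j\le k$, is log-concave.
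\end{lemma}

\pf{Lemma~\ref{lem:T}}
For $j\le p$, the coefficient of $x_{i_1}\cdots x_{i_j}$ with distinct indices is $(p)_j\mathcal D(X_{i_1},\ldots,X_{i_j},A^{[p-j]})$. When all arguments equal $Y$, this is $j!\,[x^j]\det(A+xY)$. All claims except the last follow.

For an integer $\nu\ge k$, put $\tilde A=A\oplus I_\nu$ and $\tilde X_j=X_j\oplus\nu^{-1}I_\nu$. Then
\[
\det\Big(\tilde A+\sum_jx_j\tilde X_j\Big)=\Big(1+\nu^{-1}\sum_jx_j\Big)^\nu\det\Big(A+\sum_jx_jX_j\Big).
\]
The coefficient of $x_1\cdots x_k$ on the left is $(p+\nu)_k\,\mathcal D(\tilde X_1,\ldots,\tilde X_k,\tilde A^{[p+\nu-k]})$. On the right it tends to $T(X_1,\ldots,X_k)$ as $\nu\to\infty$. Alexandrov's inequality passes to the limit.
\done

\pf{Lemma~\ref{lem:lift}}
By continuity we may assume that $A$ is positive definite. Since $T(Y^{[k]})=\sum_a\omega_aT(\bF_a,Y^{[k-1]})$, some slot $a$ satisfies
\begin{equation}\label{eq:choice}
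T(\bF_a,Y^{[k-1]})\ge T(Y^{[k]}).
\end{equation}
We show that this slot works. If $k=1$, then $\det(A+\bF_a)\ge T(\bF_a)\ge Q_1(A,Y)$, as required. Let $k\ge2$, and write $\bF=\bF_a$, $Z=Y_a$ and $\omega=\omega_a$. For $0\le\theta\le1$, put $Y(\theta)=\omega\theta\bF+(1-\omega)Z$, so that $Y(1)=Y$.

{\it Step one: balancing.} The difference
\[
T\{\theta\bF,Y(\theta)^{[k-1]}\}-T\{Z,Y(\theta)^{[k-1]}\}
\]
is nonpositive at $\theta=0$ by monotonicity. It is nonnegative at $\theta=1$ by \eqref{eq:choice}. Hence it vanishes at some $\theta_0\in[0,1]$, and there both terms equal $\bar T=Q_k\{A,Y(\theta_0)\}$.

Put $T_j=T\{(\theta_0\bF)^{[j]},Z^{[k-j]}\}$, $b_j=\binom kj\omega^j(1-\omega)^{k-j}$ and $\xi=k\omega\in(0,1]$. Expanding each argument $Y(\theta_0)$ gives
\begin{equation}\label{eq:moments}
\sum_jb_jT_j=\bar T,\qquad \sum_jjb_jT_j=\xi\,T\{\theta_0\bF,Y(\theta_0)^{[k-1]}\}=\xi\bar T.
\end{equation}

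{\it Step two: $T_1\ge\bar T$.} By \eqref{eq:moments}, $\nu_j=b_jT_j/\bar T$ is a probability distribution with mean $\xi$. Log-concavity gives $\log T_j\le(1-j)\log T_0+j\log T_1$ for all $j$. Since relative entropy is nonnegative,
\[
0\le\sum_j\nu_j\log\frac{\nu_j}{b_j}\le(1-\xi)\log\frac{T_0}{\bar T}+\xi\log\frac{T_1}{\bar T}.
\]
Suppose $T_1<\bar T$. Then $T_0>\bar T$, and log-concavity forces $T_j\le T_1<\bar T$ for all $j\ge1$. Every term of $\sum_jb_j(j-\xi)(T_j-\bar T)$ is then nonpositive, and the term $j=0$ is negative. But this sum is zero by \eqref{eq:moments}, a contradiction.

{\it Step three: returning to $\theta=1$.} Write $\det(A+x\bF+yZ)=\sum_{i,j}c_{ij}x^iy^j$, where $c_{ij}\ge0$. Then
\begin{align*}
\psi(\theta)&:=Q_{k-1}(A+\theta\bF,Z)-Q_k\{A,Y(\theta)\}\\
&=\sum_{i,j}c_{ij}\theta^i\{(k-1)_j-\omega^i(1-\omega)^j(k)_{i+j}\}.
\end{align*}
For $i\ge1$ we have $(k)_{i+j}\le k^i(k-1)_j$ and $k\omega\le1$, so the expression in braces is nonnegative. Thus $\psi$ is nondecreasing. Moreover,
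\[
Q_{k-1}(A+\theta_0\bF,Z)\ge\sum_{i\le1}\sum_jc_{ij}\theta_0^i(k-1)_j=T_1.
\]
Therefore $\psi(1)\ge\psi(\theta_0)\ge T_1-\bar T\ge0$.
\done

\pf{Theorem~\ref{thm:round}}
Initially $\omega_a\le1/n$. If all weights are at most $1/k$ and $k\ge2$, then $\omega_b/(1-\omega_a)\le1/(k-1)$. So Lemma~\ref{lem:lift} applies in every round, and a slot is always available. No slot is selected twice, which gives $n_i\le\lceil nw_i\rceil$. Chaining the $n$ inequalities yields
\[
\det\{\bF_0+\bF(\bn)\}\ge Q_n\{\bF_0,\bF(\bw)\}\ge\frac{(n)_p}{n^p}\det\{\bF_0+n\bF(\bw)\}.
\]
The last step holds because the coefficients in \eqref{eq:Q} are nonnegative and $(n)_j/n^j\ge(n)_p/n^p$ for $j\le p$.
\done

\pf{Theorem~\ref{thm:main}(i)}
Start Algorithm~\ref{alg:approx} at $w_i\propto\min\{N_i,n\}$. This point lies in $S$ and satisfies $w_i\ge w_i'/m$ for every $\bw'\in S$, so $g_0\le\log m$. Take $\epsilon=1/(2n)$.

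To control the lengths of the numbers, omit Step~$2^\circ$ and use the constant step $\alpha=\epsilon/\{p(1+\epsilon)-1\}$. The right side of \eqref{eq:gain} increases with $\rho$, so each step still reduces $g$ by at least $\epsilon^2/(7p)$. The number of rounds is therefore polynomial. Step~$3^\circ$ is solved by filling the strata in decreasing order of $\tr\{\bF(\bw)^{-1}\bF_i\}$, which makes $n\bw_o$ integral. Hence all weights have polynomial length.

Now apply Algorithm~\ref{alg:round} with $\bF_0=0$. It has at most $n+m$ slots, and its weights are always renormalized initial weights. Each value of $Q$ is obtained by interpolation from $p+1$ determinants. So this stage is polynomial as well. The output satisfies $n_i\le\lceil nw_i\rceil\le N_i$. Its efficiency is at least $c(n,p)/(1+\epsilon)\ge\gamma(p/n)$, by \eqref{eq:cgamma}.
\done

\pf{Lemma~\ref{lem:yes}}
Take a labeling that satisfies all edges, and use each column of $X_{v,\sigma(v)}$ once for every $v$. The $(u,u')$ block of $M(O)$ is
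\[
O_{u,\tau(u)}\Big(\sum_{v:\,v\sim u,\ v\sim u'}B_{vu}B_{vu'}^T\Big)O_{u',\tau(u')}^T.
\]
By \eqref{eq:B}, this is $I_q$ if $u=u'$ and zero otherwise.
\done

\pf{Lemma~\ref{lem:moment}}
Write $\gamma=\gamma(t)$. Choose $z>0$ such that
\begin{equation}\label{eq:z}
e^{-1}z^{-1}(1+zt)^{1/t}\le\gamma e^\epsilon.
\end{equation}
For $t<1$ one may take $z=1/(1-t)$, and for $t=1$ any large $z$ will do. Put
\[
\lambda=e^{4/\epsilon},\qquad\delta=\epsilon^3/(2\lambda),\qquad\eta=\min\{\epsilon/z,\ 1/(2\lambda)\}.
\]

{\it Step one: an exact formula.} Regard $\mathbb R^{Lp}$ as a sum of blocks of size $q$, indexed by the pairs $(u,\tau)$. Define a nonrandom matrix $W$ with $Lp$ rows and one column for each allocated unit. If the unit uses column $j$ of $X_{v\sigma}$, its column in $W$ contains column $j$ of $B_{vu}$ in block $(u,\pi_{vu}(\sigma))$ for each $u\sim v$, and zeros elsewhere. Each column of $W$ has squared length $t$.

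Let $R$ be the block diagonal $p\times Lp$ matrix with blocks $[O_{u1}\ \cdots\ O_{uL}]$, and let $G=WW^T+(\eta/L)I_{Lp}$. Since $RR^T=LI_p$, we have $M(O)+\eta I=RGR^T$. The Cauchy--Binet formula gives
\[
\det(RGR^T)=\sum_{|J|=|J'|=p}\det R_J\,\det G_{J,J'}\,\det R_{J'},
\]
where $R_J$ consists of the columns of $R$ indexed by $J$. Changing the sign of one column of $R$ preserves its distribution. So the terms with $J\ne J'$ have mean zero, and
\begin{equation}\label{eq:CB}
E\det\{M(O)+\eta I\}=\sum_{|J|=p}E(\det R_J)^2\,\det G_{J,J}.
\end{equation}

Let $j_{u\tau}$ be the number of elements of $J$ in block $(u,\tau)$. We have $\det R_J=0$ unless $\sum_\tau j_{u\tau}=q$ for every $u$, and we consider only such $J$ from now on. We claim that
\[
E(\det R_J)^2=\prod_u\frac{q!}{\prod_\tau(q)_{j_{u\tau}}}.
\]
To see this for one $u$, split a standard Gaussian $q\times q$ matrix into groups of $j_{u\tau}$ columns and apply the QR decomposition to each group. The orthonormal factors are uniformly distributed, and all the factors are independent. The triangular factor of a group of $j$ columns has expected squared determinant $(q)_j$. The whole matrix has expected squared determinant $q!$. This proves the claim.

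By \eqref{eq:cgamma}, $(q)_j\ge q^je^{-j^2/q}$. Also $q!\le e\sqrt q\,(q/e)^q$, and $|\det R_J|\le1$ because the columns are unit vectors. Hence
\begin{equation}\label{eq:weight}
E(\det R_J)^2\le\min\Big\{1,\ (e\sqrt q)^{|U|}\exp\Big(-p+\sum_{u,\tau}j_{u\tau}^2/q\Big)\Big\}.
\end{equation}
Define the lists $\Lambda_u=\{\tau\mid j_{u\tau}>\epsilon q\}$, each of size at most $1/\epsilon$. Call $J$ {\it spread} if $\sum_u\sum_{\tau\in\Lambda_u}j_{u\tau}\le2\epsilon p$.

{\it Step two: spread sets.} For these sets, $\sum_{u,\tau}j_{u\tau}^2/q\le3\epsilon p$. Moreover,
\begin{align*}
z^p\sum_{|J|=p}\det G_{J,J}&\le\det(I+zG)\le(1+z\eta/L)^{Lp}\det(I+zW^TW)\\
&\le e^{\epsilon p}(1+zt)^n,
\end{align*}
where the last step uses Hadamard's inequality. By \eqref{eq:z} and \eqref{eq:weight}, the spread sets contribute at most $(e\sqrt q)^{|U|}(\gamma e^{5\epsilon})^p$ to \eqref{eq:CB}.

{\it Step three: the other sets.} Fix lists $(\Lambda_u)_{u\in U}$ of size at most $1/\epsilon$. There are at most $2^{L|U|}$ choices. For each $v$, let
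\[
\mu_v=\max_\sigma\big|\{u\sim v\mid\pi_{vu}(\sigma)\in\Lambda_u\}\big|.
\]
Give each $v$ a maximizing label. Give each $u$ a uniformly random label from $\Lambda_u$, or any label if that list is empty. On average this labeling satisfies at least $\epsilon\sum_v\mu_v$ edges. Since the value is at most $\delta$,
\begin{equation}\label{eq:decode}
\sum_v\mu_v\le\delta\kappa|V|/\epsilon.
\end{equation}

Call $v$ {\it heavy} if $\sum_\sigma\tr\,\Delta_{v\sigma}>s/\epsilon^2$. At most $\epsilon^2|V|$ vertices are heavy. Consider the coordinates in the blocks $(u,\tau)$ with $\tau\in\Lambda_u$. At most $\epsilon^2|V|\kappa r/\epsilon=\epsilon p$ of them belong to heavy vertices. Let $Z$ be the set of the remaining ones. Every $J$ that has these lists and is not spread satisfies $|J\cap Z|\ge\epsilon p$.

A unit allocated at $v$ contributes at most $(t/\kappa)\mu_v$ to $\sum_{a\in Z}(WW^T)_{aa}$, and it contributes nothing if $v$ is heavy. By \eqref{eq:decode},
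\[
\sum_{a\in Z}G_{aa}\le\frac t\kappa\cdot\frac s{\epsilon^2}\cdot\frac{\delta\kappa|V|}\epsilon+\eta p=\Big(\frac\delta{\epsilon^3}+\eta\Big)p\le\frac p\lambda.
\]
Also $\tr\,G\le(1+\eta)p\le2p$. Hadamard's inequality now gives
\begin{align*}
\sum_{J:\,|J\cap Z|\ge\epsilon p}\det G_{J,J}
&\le\lambda^{-\epsilon p}\prod_{a\in Z}(1+\lambda G_{aa})\prod_{a\notin Z}(1+G_{aa})\\
&\le e^{-4p+p+2p}\le\gamma^p.
\end{align*}
Using the bound $1$ in \eqref{eq:weight}, the sets that are not spread contribute at most $2^{L|U|}\gamma^p$.

The two contributions add up to at most $(e\sqrt q+2^L)^{|U|}(\gamma e^{5\epsilon})^p\le(\gamma e^{6\epsilon})^p$.
\done

\pf{Lemma~\ref{lem:derand}}
In this proof, a constant is a number that depends neither on $j_0$ nor on the instance.

{\it Step one: reduction to short products.} By \eqref{eq:B}, $X_{v\sigma}X_{v\sigma}^T$ is block diagonal. For $u\sim v$, its $u$th block is at most $\sum_\tau O_{u\tau}B_{vu}B_{vu}^TO_{u\tau}^T$ in the positive semi-definite order. Summing over $v$ and $\sigma$ shows that $0\preceq M(O)\preceq KL^2I$ for every $O$ and every allocation under consideration.

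Choose a polynomial $P(x)=\sum_{j=0}^\ell P_jx^j$, with $\ell\ge1$, that is within $\epsilon$ of $\log(x+\eta)$ on $[0,KL^2]$. It suffices to arrange that
\begin{equation}\label{eq:trace}
\big|\tr\,P\{M(O^*)\}-E\,\tr\,P\{M(O)\}\big|\le\epsilon p.
\end{equation}

The $(u,u')$ block of $M(O)$ is the sum, over common neighbors $v$ and labels $\sigma$, of
\[
O_{u,\pi_{vu}(\sigma)}\,(B_{vu}\Delta_{v\sigma}B_{vu'}^T)\,O_{u',\pi_{vu'}(\sigma)}^T.
\]
The middle factors have operator norm at most $K$. They lie in a set $\mathcal C$ of at most $(\kappa D)^2(K+1)^s$ matrices that does not depend on the instance. For $1\le j\le\ell$, the trace of $M(O)^j$ is thus a sum of at most $|U|(\kappa DL)^j$ terms of the form
\begin{equation}\label{eq:word}
\tr\prod_{i=1}^jO_{a_i}C_iO_{b_i}^T,\qquad C_i\in\mathcal C.
\end{equation}
The indices $a_i,b_i$ in one term are pairs $(u,\tau)$ whose vertices lie on a closed walk of length $2j$. Define the constants
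\[
\beta=\frac{\epsilon}{1+\sum_{j\ge1}|P_j|(\kappa DL)^j},\qquad\chi=(\kappa D)^\ell+1.
\]

{\it Step two: a fixed list of matrices.} We claim that, for large $j_0$, there are rational orthogonal matrices $\tilde O_a$, $a\in[\chi]\times[L]$, with the following property. Every expression \eqref{eq:word} with $j\le\ell$ and indices in $[\chi]\times[L]$, evaluated at these matrices, is within $\beta q$ of its mean under independent uniform orthogonal matrices.

We use the following concentration inequality (Meckes, 2019, Theorem~5.17). Let $\Psi$ be a function of independent uniform elements of ${\rm SO}(q)$ that is $\mathcal L$-Lipschitz for the Euclidean distance on all their entries. Then
\[
\Pr(|\Psi-E\Psi|\ge x)\le2\exp\{-(q-2)x^2/(24\mathcal L^2)\}.
\]
Each expression \eqref{eq:word} is Lipschitz with $\mathcal L=2\ell K^\ell\sqrt q$. So it deviates from its mean by $\beta q/3$ or more with probability at most $2e^{-c_1q^2}$, for a constant $c_1>0$. Since $s/q$ is a constant, there are at most $e^{c_2q}$ expressions, for a constant $c_2$. For large $q$, some choice of matrices therefore makes all the deviations smaller than $\beta q/3$.

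A uniform orthogonal matrix is obtained from a uniform element of ${\rm SO}(q)$ by giving its first column a random sign. This is a change of rank at most one and norm at most $2$. Hence the means of \eqref{eq:word} over the two groups differ by at most $4\ell K^\ell$, which is below $\beta q/3$ for large $q$. Finally, rational matrices are dense in ${\rm SO}(q)$ by the Cayley transform. We may therefore make the chosen matrices rational while changing each expression by less than $\beta q/3$. This proves the claim.

{\it Step three: assignment.} For fixed $j_0$, the list $(\tilde O_a)$ is a fixed finite object and is part of the algorithm. Color $U$ greedily with $\chi$ colors so that distinct vertices at distance at most $2\ell$ have different colors. Set $O^*_{u\tau}=\tilde O_{({\rm color}(u),\tau)}$.

Within one term \eqref{eq:word} of $\tr\,M(O)^j$, distinct pairs $(u,\tau)$ receive distinct indices in the list. So the value of that term at $O^*$ is within $\beta q$ of its expectation under $E$. Summing over the terms, and using $p=q|U|$, gives \eqref{eq:trace} for all the allocations at once.
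\done

\pf{Theorem~\ref{thm:main}(ii)}
It suffices to obtain the bound $\{\gamma(t)e^{10\epsilon}\}^p\phi$ in case (b) for arbitrarily small $\epsilon>0$. Choose the constants in the following order. Take $\delta$ and $\eta$ from Lemma~\ref{lem:moment}. Take $K$ so large that $\log(1+tK/\eta)\le\epsilon tK$. Take $\kappa,D,L$ from the Label Cover theorem for this $\delta$. Finally, take $j_0$ large enough for the Hadamard matrix and for Lemmas~\ref{lem:moment} and~\ref{lem:derand}.

Given a Label Cover instance, form the settings of Subsection~\ref{sec:reduction} with $O=O^*$. Let the $\bh_i$ be these vectors multiplied by $\sqrt s$, and let $\phi=s^p$. The $\bh_i$ are rational and are computed in polynomial time, and $f(\bn)=\phi\det M(O^*)$. If the instance has value $1$, Lemma~\ref{lem:yes} gives case (a).

Suppose the value is at most $\delta$, and take any exact allocation. Write $M(O^*)=M_1+M_2$, where $M_2$ collects the settings used more than $K$ times. Then $M_2$ has rank at most $n/K$ and trace at most $p$. Therefore
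\[
\det(I+M_2/\eta)\le(1+tK/\eta)^{n/K}\le e^{\epsilon p}.
\]
The matrix $M_1$ comes from an allocation of at most $n$ units with counts at most $K$. Lemma~\ref{lem:derand}, Jensen's inequality and Lemma~\ref{lem:moment} give $\det(M_1+\eta I)\le\{\gamma(t)e^{9\epsilon}\}^p$. Since $(M_1+\eta I)^{-1}\preceq\eta^{-1}I$,
\[
\det M(O^*)\le\det(M_1+\eta I)\det(I+M_2/\eta)\le\{\gamma(t)e^{10\epsilon}\}^p.
\]
This is case (b).
\done

\pf{Corollary~\ref{cor:simplex}}
For $n=p$, we have $\max_\bn f(\bn)=\Theta^2$, where $\Theta$ is the largest absolute $p\times p$ subdeterminant of $(\bh_1,\ldots,\bh_m)$. The first claim is thus Theorem~\ref{thm:main}(ii) with $t=1$.

A largest simplex in the convex hull of ${\mathbf 0},\bh_1,\ldots,\bh_m$ can be chosen with its vertices among these points. Its volume therefore lies between $\Theta/p!$ and $(p+1)\Theta/p!$. The dimension in the reduction can be made arbitrarily large, so the factor $p+1$ is absorbed by an arbitrarily small change in $b$.
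\done

\pf{Lemma~\ref{lem:clc}}
Fix one pair of variables $(y,z)$, and write $\alpha$ for the corresponding exponent. Give all other variables positive values, so that $g=a+by+cz+dyz$ with nonnegative coefficients. Then $ad\le\mu bc$ with $\mu=2$. This is trivial if $a=0$, and otherwise it follows because the Hessian of $\log g$ at the origin is negative semi-definite. If $g$ is real stable, the standard criterion for a bivariate multiaffine polynomial gives the same inequality with $\mu=1$.

Put $\psi=\alpha^\alpha(1-\alpha)^{1-\alpha}$, with $0^0=1$, and note that $(\alpha/e)^\alpha\le\psi\le1$. If $a>0$, then
\[
g(y/\mu,z)\le(a+by)(a+cz)/a.
\]
Since $\inf_{y>0}(a+by)/y^\alpha=a^{1-\alpha}b^\alpha/\psi$, and similarly for $z$, we get
\[
\inf_{y,z>0}\frac{g(y,z)}{y^\alpha z^{1-\alpha}}\le\mu^\alpha\,\frac{b^\alpha c^{1-\alpha}}{\psi^2}\le\mu^\alpha\,\frac{b+c}\psi\le\Big(\frac{\mu e}\alpha\Big)^\alpha(b+c).
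\]
The middle step is the weighted inequality of arithmetic and geometric means. If $a=0$, letting $y=z\to0$ bounds the infimum by $b+c$, so the final bound still holds.

As a polynomial in the other variables, $b+c=(\partial_y+\partial_z)g|_{y=z=0}$ belongs to the same class as $g$. Eliminating the pairs one at a time gives $\Phi(g)\ge(\mu e)^{-p}C_\alpha(g)$.
\done

\pf{Theorem~\ref{thm:matroid}}
The first bound follows by applying Lemma~\ref{lem:clc} to \eqref{eq:g}. The second factor of \eqref{eq:g} is always real stable (Laddha, 2026, Corollary~2.2). The first factor is a positive multiple of $(\sum_a\partial_{y_a})^{n-p}\sum_B\lambda^By^B$, so it is real stable whenever $\sum_By^B$ is. This gives the second bound. The uniform matroid of rank $p$ belongs to the stable class, so the last claim follows from Theorem~\ref{thm:main}(ii) with $t=1$.
\done

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
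\item Anari, N. and Oveis Gharan, S. (2017). A generalization of permanent inequalities and applications in counting and optimization. {\it Proc.\ STOC}.
\item Anari, N., Oveis Gharan, S. and Vinzant, C. (2018). Log-concave polynomials, entropy, and a deterministic approximation algorithm for counting bases of matroids. {\it Proc.\ FOCS}.
\item Arora, S., Lund, C., Motwani, R., Sudan, M. and Szegedy, M. (1998). Proof verification and the hardness of approximation problems. {\it J.\ ACM} 45, 501--555.
\item Bansal, N., Li, W., Singh, M. and Xu, Y. (2026). Iterative rounding for determinant maximization and real stable polynomials. arXiv:2612.11506.
\item Bansal, N. and Xu, Y. (2026). Efficient algorithms for subdeterminant maximization under partition matroids. arXiv:2609.18103.
\item Chen, X. and Liu, K. (2026). An FPRAS for counting common bases of two matroids. arXiv:2610.06724.
\item \c{C}ivril, A. and Magdon-Ismail, M. (2013). Exponential inapproximability of selecting a maximum volume sub-matrix. {\it Algorithmica} 65, 159--176.
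\item Di Summa, M., Eisenbrand, F., Faenza, Y. and Moldenhauer, C. (2015). On largest volume simplices and sub-determinants. {\it Proc.\ SODA}, 315--323.
\item Feige, U. (1998). A threshold of $\ln n$ for approximating set cover. {\it J.\ ACM} 45, 634--652.
\item Huang, Y., Tong, L. and Yang, J. (2022). Constrained D-optimal design for paid research study. arXiv preprint, July 2022.
\item Khachiyan, L. G. (1996). Rounding of polytopes in the real number model of computation. {\it Math.\ Oper.\ Res.} 21, 307--320.
\item Koutis, I. (2006). Parameterized complexity and improved inapproximability for computing the largest $j$-simplex in a $V$-polytope. {\it Inform.\ Process.\ Lett.} 100, 8--13.
\item Laddha, A. (2026). An $e^{2d}$-approximation algorithm for determinant maximization under matroid constraints. arXiv:2612.36209.
\item Lau, L. C., Wang, R. and Zhou, H. (2024). Experimental design using interlacing polynomials. arXiv:2410.11390.
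\item Lau, L. C. and Zhou, H. (2022). A local search framework for experimental design. {\it SIAM J.\ Comput.} 51, 900--951.
\item Madan, V., Singh, M., Tantipongpipat, U. and Xie, W. (2019). Combinatorial algorithms for optimal design. {\it Proc.\ COLT}.
\item Meckes, E. S. (2019). {\it The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.
\item Nikolov, A. (2015). Randomized rounding for the largest simplex problem. {\it Proc.\ STOC}, 861--870.
\item Raz, R. (1998). A parallel repetition theorem. {\it SIAM J.\ Comput.} 27, 763--803.
\item Schneider, R. (2014). {\it Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press.
\item Singh, M. and Xie, W. (2020). Approximation algorithms for D-optimal design. {\it Math.\ Oper.\ Res.} 45, 1512--1534.
\item Sun, Y. and Vondr\'ak, J. (2026). Determinant maximization subject to a partition matroid constraint via stable distributions. arXiv:2609.17407.
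\item Wallis, J. S. (1976). On the existence of Hadamard matrices. {\it J.\ Combin.\ Theory Ser.\ A} 21, 188--195.
\item Zhao, R. and Freund, R. M. (2023). Analysis of the Frank--Wolfe method for convex composite optimization involving a logarithmically-homogeneous barrier. {\it Math.\ Program.} 199, 123--163.
\end{list}

\end{document}
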